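# $(1,k)$ CFT with flat connections and skein algebras at roots of unity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the conformal blocks of the triplet algebra of central charge $1-6(k-1)^2/k$, twisted by an $\mathrm{SL}_2(\mathbb C)$ local system on a compact curve of genus $g\ge2$. Outside finitely many points of the character variety they form a space of dimension $2^gk^{3g-3}$, as predicted by non-semisimple TQFT.

Verlinde loop operators make this space a representation of the Kauffman bracket skein algebra at $A=e^{\pi i/2k}$, whose central character is the local system. We prove that the generic irreducible representations of the skein algebra arise in this way, and that their intertwiners give the monodromy of the blocks under isomonodromic deformations.

## 1 Introduction

**Context.** Isomonodromic tau functions are Fourier series of Virasoro conformal blocks with $c=1$ [GIL12, ILT14]. Bershtein, Grigorev and Shchechkin [BGS26] studied analogous series on punctured spheres for $c=1-6(k-1)^2/k$. Following a proposal of Teschner, they regard these $k$-tau functions as conformal blocks of the triplet algebra $\mathcal W=\mathcal{FT}_k(\mathfrak{sl}_2)$ twisted by a local system. Their stated motivation is the link between this algebra, quantum groups at roots of unity and 3d TQFT.

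According to Creutzig, Dimofte, Garner and Geer [CDGG21], twisted blocks should be the state spaces of a non-semisimple TQFT. For a generic abelian connection these state spaces have dimension $2^gk^{3g-3}$, cf. [BCGP16]. The problem of computing twisted blocks is also raised by Feigin and Lentner [FL22].

The same number occurs in topology. Bonahon and Wong [BW16] attached a local system to an irreducible representation of the skein algebra at a root of unity. Frohman, Kania-Bartoszynska and Lê [FKL19, FKL21] proved that generically it determines the representation, and that at a root of order $4k$ the dimension is $2^gk^{3g-3}$. We prove that these representations are the spaces of twisted conformal blocks.

**Results of the paper.** Fix $k\ge2$ and a closed oriented surface $\Sigma$ of genus $g\ge2$. Put
$$A=e^{\pi i/2k},\qquad D=2^gk^{3g-3},\qquad G=\mathrm{PSL}_2(\mathbb C),\qquad \mathcal R=\operatorname{Hom}(\pi_1\Sigma,\mathrm{SL}_2(\mathbb C)).$$
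Call $\rho\in\mathcal R$ *exceptional* if its semisimplification is $\eta\oplus\eta^{-1}$ with $\eta^4=1$. There are finitely many exceptional characters.

For a point $C$ of Teichmüller space, let $\mathcal B(C,\rho)$ be the space of conformal blocks of $\mathcal W$ twisted by $\rho$ (Definition 4.1). Let $\mathrm{Sk}$ be the skein algebra of $\Sigma$ at $A$, and define the polynomial $\mathsf T_k$ by $\mathsf T_k(x+x^{-1})=x^k+x^{-k}$.

**Theorem 1.1.** *Let $\rho$ be non-exceptional.*

*i) $\dim\mathcal B(C,\rho)=D$. These spaces form a holomorphic vector bundle, with a projectively flat connection along Teichmüller space.*

*ii) There is a representation $\mathsf L\colon\mathrm{Sk}\to\operatorname{End}\mathcal B(C,\rho)$ that is holomorphic in $\rho$ and commutes with the connection. The center of $\mathrm{Sk}$ acts by scalars. Namely, for every multicurve $\beta$ vanishing in $H_1(\Sigma,\mathbb Z_2)$,*
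$$\prod_{\gamma\subset\beta}\mathsf T_k(\mathsf L_\gamma)=\epsilon(\beta)\prod_{\gamma\subset\beta}\operatorname{tr}\rho(\gamma),\tag{1.1}$$
*where the sign $\epsilon(\beta)$ is independent of $C$ and $\rho$.*

*iii) Suppose that $\rho$ is irreducible and has trivial centralizer in $G$. Then $\mathcal B(C,\rho)$ is the unique irreducible representation of $\mathrm{Sk}$ with central character (1.1). These characters fill a Zariski open dense subset of the spectrum of the center.*

*iv) For such $\rho$ and a mapping class $f$, the monodromy $U_f\colon\mathcal B(C,\rho)\to\mathcal B(C,f_*\rho)$ of the connection is, up to a scalar, the unique operator with $U_f\mathsf L_x=\mathsf L_{f(x)}U_f$ for all $x\in\mathrm{Sk}$.*

Part iv) is a Drinfeld–Kohno type theorem in the presence of a nonabelian flat connection. Its intertwiners are the analogues, at roots of order $4k$, of those in the volume conjecture of [BWY21]. For irreducible $\rho$ we also construct a basis of $\mathcal B(C,\rho)$ from convergent Fourier series of Virasoro blocks (Theorem 5.3). No analytic property of conformal blocks is assumed.

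**Discussion.** The rational counterpart of Theorem 1.1 is the identification of WZW blocks with skein theory by Andersen and Ueno [AU15]. Virasoro blocks with $c>25$ are treated in [TV15, BGKRX26]. Untwisted blocks of $C_2$-cofinite algebras are studied in [GZ23] and its sequels. For $k=2$ the dimension is accessible through symplectic fermions, cf. [Gai16, CDGG21].

Several of our tools are borrowed. The treatment of propagation, finiteness and sewing adapts [TUY89, AN03, FBZ04, Gui26]. Loop operators come from [AGGTV10, DGOT10]. The three-point block of Lemma 5.2 is a version of the periodic vertex operator of [BGS26].

We do not treat exceptional characters, surfaces with punctures, or higher rank. We also do not compute the signs in (1.1) or normalize the operators $U_f$.

**Plan of the paper.** Section 2 collects the topological input. Section 3 describes twisted modules. Section 4 defines twisted blocks and proves convergence of sewing. We compute the dimension in Section 5 and study the skein action in Section 6. Four lemmas are proved in the appendix.

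## 2 Local systems and skein algebra

### 2.1 Pants decompositions

The variety $\mathcal R$ is irreducible [RBC96], and irreducible representations form a smooth dense open subset of it.

**Proposition 2.1.** *Let $\rho$ be irreducible, or diagonal and non-exceptional. There is a pants decomposition $(\gamma_e)$ with $\operatorname{tr}\rho(\gamma_e)\ne\pm2$ for all $e$. In the first case it can be chosen so that $\rho$ is irreducible on every pair of pants.*

*Proof.* The irreducible case is the main theorem of [DLS22]. For $\rho=\eta\oplus\eta^{-1}$ we need $\eta^2(\gamma_e)\neq1$.

Take a decomposition whose dual graph is a cycle of length $2g-2$ with every other edge doubled. Orient all edges from one class of this bipartite graph to the other. Put $1$ on each doubled edge and $-2$ on each simple edge. These numbers sum to zero at every vertex, so they are the values on the $\gamma_e$ of a primitive class in $H^1(\Sigma,\mathbb Z)$.

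If $\eta^2$ has finite order $m\ge3$, then $\eta^2=e^{2\pi if/m}$ for a primitive class $f$. The claim follows because mapping classes act transitively on primitive classes. If $\eta^2$ has infinite order, its kernel lies in a hyperplane of $H_1(\Sigma,\mathbb Q)$. By Zariski density of $\mathrm{Sp}_{2g}(\mathbb Z)$, some mapping class moves all the nonzero classes $[\gamma_e]$ off this hyperplane. ∎

### 2.2 Skein algebra

The algebra $\mathrm{Sk}$ is spanned by framed links in $\Sigma\times[0,1]$, multiplied by stacking, modulo the Kauffman relations. A crossing equals $A$ times one smoothing plus $A^{-1}$ times the other, and a trivial circle equals $-A^2-A^{-2}$.

A multicurve is a disjoint union of non-contractible simple closed curves. It is *even* if it vanishes in $H_1(\Sigma,\mathbb Z_2)$. Put
$$\beta^{(k)}=\prod_{\gamma\subset\beta}\mathsf T_k(\gamma),\qquad \operatorname{tr}_\beta(\rho)=\prod_{\gamma\subset\beta}\operatorname{tr}\rho(\gamma).$$
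The $\operatorname{tr}_\beta$ form a basis of regular functions on the character variety $\mathcal X$ [CM12]. Those with even $\beta$ therefore form a basis of functions on $\mathcal X^{\rm ev}=\mathcal X/H^1(\Sigma,\mathbb Z_2)$.

**Theorem 2.2** ([FKL19, FKL21, FKL23]). *The elements $\beta^{(k)}$ with even $\beta$ form a basis of the center $Z$ of $\mathrm{Sk}$, which is a finitely generated domain. For every smooth point $\mathfrak m$ of $\operatorname{Spec}Z$ one has $\mathrm{Sk}/\mathfrak m\,\mathrm{Sk}\cong\operatorname{Mat}_D(\mathbb C)$.*

## 3 Triplet algebra and its twisted modules

### 3.1 Bosonization and known facts

Let $[\alpha_m,\alpha_n]=2km\,\delta_{m+n,0}$. Let $\mathbb F_p$ be the Fock module with highest vector $|p\rangle$ and $\alpha_0=k-1-2p$. With respect to $T=\frac1{4k}{:}\alpha^2{:}+\frac{k-1}{2k}\partial\alpha$, the vector $|p\rangle$ has weight
$$\Delta(p)=\frac{p^2}k-\frac{(k-1)^2}{4k}.$$
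For $2p\notin\mathbb Z$ the module $\mathbb F_p$ is an irreducible Virasoro Verma module.

Let $Q=\operatorname{Res}e^{\alpha}(z)$. The triplet algebra $\mathcal W$ is the subalgebra of the lattice algebra of $\mathbb Z\alpha$ strongly generated by $T$ and the primary fields
$$W^+=e^{-\alpha},\qquad W^0=QW^+,\qquad W^-=Q^2W^+$$
of weight $d=2k-1$. We write $W(z)=\sum W_nz^{-n-d}$. We use four facts.

**(W1)** [AM08, ALM13] The algebra $\mathcal W$ is simple, self-dual and $C_2$-cofinite. Each $W$ has a Virasoro null vector at level 3. The group $G$ acts on $\mathcal W$ fixing $T$, and the component of spin $m$ starts at weight $m(mk+k-1)$. The $W$'s span the adjoint representation.

We write $W^a$ for $a\in\mathfrak{sl}_2$, so that $W^0$ corresponds to $\mathsf h=\operatorname{diag}(1,-1)$. The torus gives the grading $\mathcal W=\bigoplus\mathcal W_n$ with $W^\pm\in\mathcal W_{\pm1}$.

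**(W2)** [Ada03] The singlet algebra $\mathcal W_0$ is strongly generated by $T$ and $W^0$. One has $W^0_0|p\rangle=\mathsf w(p)|p\rangle$, where $\mathsf w(p)=\binom{k-1-2p}{2k-1}$ is odd in $p$. Evaluation on $|p\rangle$ identifies the Zhu algebra of $\mathcal W_0$ with $\mathfrak A=\mathbb C[\Delta(p),\mathsf w(p)]\subset\mathbb C[p]$.

**(W3)** [CMY23] If $2p_1,2p_2,2p_1+2p_2\notin\mathbb Z$, the fusion product of the $\mathcal W_0$-modules $\mathbb F_{p_1}$ and $\mathbb F_{p_2}$ is $\bigoplus_{l=0}^{k-1}\mathbb F_{p_1+p_2+l-(k-1)/2}$.

**(W4)** [TW13, MY20] There is a simple $G$-equivariant $\mathcal W$-module $\mathbb X$ with a one-dimensional lowest space $\mathbb C\chi$ of weight $h=\frac3{4k}-\frac12$. The vector $\chi$ has a null vector at level 2. For $k\ge3$, the product $\mathbb X\boxtimes\mathbb X$ is the sum of $\mathcal W$ and a simple module of lowest weight $\frac2k-1$. For $k=2$ it is the projective cover of $\mathcal W$, whose endomorphisms are spanned by the identity and a map through $\mathcal W$.

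Since $W^0_0W^+=\binom{-2k}{2k-1}W^+\neq0$, equivariance gives
$$W^a(z)W^b(w)-W^b(z)W^a(w)=\frac{\kappa\,W^{[a,b]}(w)}{(z-w)^d}+\text{less singular terms},\qquad\kappa\ne0.\tag{3.1}$$

Let $\mathcal E\colon\mathbb X\times\mathbb X\to\mathcal W$ be the intertwining operator with $\mathcal E(\chi,z)\chi=z^{-2h}(\mathbf 1+\cdots)$. It is unique and $G$-equivariant, and defines $\mathrm{ev}\colon\mathbb X\boxtimes\mathbb X\to\mathcal W$. The braiding $\mathsf R$ acts in a channel of lowest weight $h'$ by $e^{\pi i(h'-2h)}$. Hence (W4) gives
$$e^{2\pi ih}=-A^3,\qquad\mathrm{ev}\circ\mathsf R=-A^{-3}\,\mathrm{ev},\qquad \mathsf R-A=\iota\circ\mathrm{ev}\tag{3.2}$$
for some homomorphism $\iota\colon\mathcal W\to\mathbb X\boxtimes\mathbb X$.

### 3.2 Twisted modules

A *$\lambda$-twisted module* $N$ has operators with $Y(u,z)x\in z^{n\lambda}N((z))$ for $u\in\mathcal W_n$, satisfying the Borcherds identity. No grading is assumed. The submodule generated by $x$ is spanned by the coefficients of the series $Y(u,z)x$. The set of $u$ with $Y(u,z)x=0$ is an ideal, so simplicity gives
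$$Y(u,z)x\ne0\quad\text{for }u\neq0,\ x\ne0.\tag{3.3}$$

The lattice construction makes $\mathbb M_p=\bigoplus_{n\in\mathbb Z}\mathbb F_{p+nk}$ a $2p$-twisted module.

Consider a vector killed by $L_n$ and $W^0_n$ for $n>0$. It has *type $p$* if $L_0$ and $W^0_0$ act on it by $\Delta(p)$ and $\mathsf w(p)$. It is *$\lambda$-highest* if it is killed by $W^+_{n+1-\lambda}$ and $W^-_{n+\lambda}$ for $n\ge0$. Put
$$\Pi_\lambda=\{(\lambda+j)/2:\ j=-k,\dots,k-1\}.$$

**Proposition 3.1.** *Let $\lambda\notin\mathbb Z$ and let $N$ be a $\lambda$-twisted module.*

*i) Let $2p\in\lambda+\mathbb Z$. Then $\mathbb M_p$ is simple, its contragredient is $\mathbb M_{-p}$, and*
$$W^\pm(z)|p\rangle=z^{\pm2p-k+1}\big(c_\pm|p\pm k\rangle+O(z)\big),\qquad c_\pm\ne0.\tag{3.4}$$
*Every vector of type $p$ in $N$ is the image of $|p\rangle$ under a unique homomorphism $\mathbb M_p\to N$.*

*ii) Every $\lambda$-highest vector $v\in N$ is a sum of vectors of types $p\in\Pi_\lambda$, obtained from $v$ by polynomials in $L_0$ and $W^0_0$.*

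*Proof.* i) By (3.3) the series $W^\pm(z)|p\rangle$ is nonzero. Its leading coefficient is a singular vector of an irreducible Verma module, which gives (3.4). The Fock summands are pairwise non-isomorphic Virasoro modules, so (3.4) implies simplicity.

Let $v$ have type $p$. Grade $N[\zeta^{\pm1}]$ by letting $\mathcal W_n$ act with an extra factor $\zeta^n$. Let $N'$ be the graded submodule of $N[\zeta^{\pm1}]\oplus\mathbb M_p$ generated by $x=(v,|p\rangle)$. The Virasoro module $N_1$ generated by $x$ is isomorphic to $\mathbb F_p$.

Suppose that $W^0(z)x$ is nonzero modulo $N_1$. The level 3 null vector forces its leading exponent to solve a monic cubic equation depending only on $\Delta(p)$. The same equation holds in $\mathbb M_p$, so its roots are $\pm2p-k+1$ and $-d$. The exponent is an integer, hence equals $-d$. But $W^0_0x\in N_1$, a contradiction. Thus $N_1$ is stable under $\mathcal W_0$, and it is the degree zero part of $N'$.

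The kernel of $N'\to\mathbb M_p$ is therefore graded and vanishes in degree zero. By (3.3) it is zero. The required homomorphism is $\mathbb M_p\cong N'\to N$, with $\zeta=1$. Applying this to the contragredient of $\mathbb M_p$, whose top vector has type $-p$, proves the remaining claim.

ii) Strong generation implies that all positive modes of $\mathcal W_0$ kill $v$, so $\mathfrak A$ acts on $v$. By assumption $W^+(z)v=O(z^{\lambda-d})$ and $W^-(w)v=O(w^{1-\lambda-d})$.

Apply the Borcherds identity for $W^+(z)$ and $W^-(w)$ to $v$, with multiplier $z^{d-\lambda}(z-w)^{-m}$, $m\ge1$. One of the two products has no residue in $z$, and the other is $O(w^{1-\lambda-d})$. The coefficient of $w^{1-\lambda-d-m}$ then says that $v$ is killed by the class $R_m\in\mathfrak A$ of
$$\operatorname{Res}_x(1+x)^{d-\lambda}x^{-m}W^+(x)W^-.$$

We evaluate $R_m$ on $|p\rangle$. Locality and the exponents at $0$ and $\infty$ give
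$$\langle p|W^+(z)W^-(1)|p\rangle=z^{2p-k+1}P_p(z)(z-1)^{-2d},$$
where $P_p$ is polynomial in $p$ and $z$, and $P_p(1)\ne0$. If $2p\notin\mathbb Z$, then (3.4) shows that $P_p(0)\neq0$ and $\deg P_p=2k-2$.

So $R_m(p)$ is the Taylor coefficient of order $2d+m-1$ at $z=1$ of $z^{2p-\lambda+k}P_p(z)$. All $R_m(p)$ vanish exactly when this function is a polynomial of degree at most $4k-3$. This forces $2p\in\lambda+\mathbb Z$, and then $p\in\Pi_\lambda$.

At such $p$ the derivatives $R_m'(p)$ do not all vanish, because the $p$-derivative of the function contains $\log z$. Every point of $\operatorname{Spec}\mathfrak A$ comes from some $p$, and $p$ is a local coordinate where $\mathsf w(p)\ne0$. Hence $\mathfrak A/(R_m)_{m\ge1}$ is the algebra of functions on $\Pi_\lambda$. ∎

## 4 Twisted conformal blocks

### 4.1 Correlators and Ward identities

Let $Y$ be a compact Riemann surface $\bar Y$, possibly disconnected, with finitely many points removed. Let $P$ be a flat $G$-bundle on $Y$ with semisimple local monodromies. A *chart* is a local coordinate together with a flat trivialization of $P$. At each puncture fix a coordinate $z$ and a multivalued flat trivialization with monodromy $\exp(\pi i\lambda\mathsf h)$.

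**Definition 4.1.** A *system of correlators* $\omega$ is a collection of multilinear functions $\langle v_1(z_1)\cdots v_m(z_m)\rangle_\omega$, with $m\ge0$ and $v_i\in\mathcal W$, holomorphic at distinct points of $Y$. They are symmetric, covariant under changes of chart, unchanged by insertion of $\mathbf 1$, and satisfy the OPE of $\mathcal W$. At a puncture, for $v\in\mathcal W_n$, the function $z^{-n\lambda}\langle v(z)\cdots\rangle_\omega$ has a pole of order bounded in terms of $v$ and $\omega$ only.

Denote the space of such systems by $\operatorname{Cor}(Y)$. Contour integrals around the punctures give it commuting twisted module structures. A *conformal block* with modules $M_i$ at the punctures is a homomorphism $\bigotimes M_i\to\operatorname{Cor}(Y)$. For a compact curve $C$ with the bundle defined by $\rho$, we put $\mathcal B(C,\rho)=\operatorname{Cor}(C)$.

Adding a puncture with the vacuum module does not change the space of blocks, since the image of $\mathbf 1$ is a system regular at that point. We add such auxiliary points freely.

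**Ward identities.** Choose a projective structure on $\bar Y$ and use projective coordinates. The correlators of the generators pair with sections of
$$\mathcal G=K^{-1}\oplus(\operatorname{ad}P\otimes K^{1-d}).$$
We extend $\mathcal G$ over the punctures by the frame $z^{-\lambda}W^+,W^0,z^\lambda W^-$. Meromorphic sections act on the modules by residues: $z^{n+1}\partial_z$ acts by $L_n$, and $z^n(z\partial_z)^{d-1}W^a$ acts by $W^a_n$.

**Lemma 4.2.** *Split the punctures as $S\sqcup S'$, where $S$ meets every component, and let $\mathbf M=\bigotimes_{i\in S}M_i$. Suppose that $\phi\in\mathbf M^*$ vanishes on $\mathsf g\mathbf M$ for all sections $\mathsf g$ of $\mathcal G$ that have poles only at $S$ and vanish to a fixed order at $S'$. Then there is a unique homomorphism $\Psi\colon\mathbf M\to\operatorname{Cor}(Y)$ with $\phi(\mathbf v)=\langle\ \rangle_{\Psi(\mathbf v)}$.*

The proof is in Appendix A.1. For $S'=\varnothing$, the lemma and the residue theorem identify blocks with functionals satisfying these Ward identities.

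### 4.2 Families and the connection

Consider a proper family $\pi\colon\mathcal C\to B$ of at most nodal curves over a reduced complex space. Let $S$ be a set of smooth marked points meeting every component of every fiber, each carrying $\mathcal W$ or $\mathbb X$. Let $\mathcal G$ be a coherent sheaf that has the above form near $S$. Its sections with poles at $S$ define Ward relations in $\mathbf M\otimes\mathcal O_B$. Denote the quotient by $\mathcal H$.

**Lemma 4.3.** *Every point of $B$ has a neighborhood $U$ and vectors $\mathbf e_1,\dots,\mathbf e_r\in\mathbf M$ such that each $\mathbf v\in\mathbf M$ is an $\mathcal O(U)$-linear combination of them modulo Ward relations. The sheaf $\mathcal H$ is coherent, and its fibers are dual to the spaces of blocks of the fibers. In particular, the dimension of these spaces is upper semicontinuous.*

The proof is in Appendix A.2.

**Connection.** Suppose now that the fibers are smooth and that $P$ is flat on the total space, so the family is isomonodromic. Lift a vector field $\xi$ on $B$ to a vector field on $\mathcal C$ with poles at $S$. Write the lift as $\xi+\nu\partial_z$ near $S$, and let $T(\nu)$ be the action of $\nu\partial_z$ on $\mathbf M$. A family of blocks is *flat* along $\xi$ if
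$$\xi\,\phi(\mathbf v)=-\phi\big(T(\nu)\mathbf v\big).\tag{4.1}$$

Since $G$ commutes with the Virasoro algebra, the local computations of the untwisted theory [TUY89, FBZ04, Gui26] apply:

- Two lifts differ by a Ward relation.
- The commutator of $\xi-T(\nu)$ with a section of $\mathcal G$ is the Lie derivative of that section along the lift.
- The curvature is the scalar given by the Virasoro cocycle of the $\nu$'s.

So $\mathcal H$ has a projectively flat connection and is locally free. In particular, $\dim\mathcal B(C,\rho)$ does not depend on $C$. Changing the projective structures changes the connection by a scalar form.

If $\xi$ only moves marked points and their projective coordinates, we can take $\nu$ in the span of $1,z,z^2$. The curvature therefore vanishes on any pair of directions that includes such a $\xi$.

### 4.3 Sewing

**Plumbing family.** Take two punctures with coordinates $x,y$ and twists $\lambda,-\lambda$, where $0\le\operatorname{Re}\lambda<1$ and $\lambda\ne0$. Glue the curve by $xy=q$ and the bundle by $W^\pm_{(y)}=s^{\pm1}W^\pm_{(x)}$, $W^0_{(y)}=W^0_{(x)}$. We use the coordinates
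$$a=sq^\lambda,\qquad b=s^{-1}q^{1-\lambda},\qquad q=ab.$$
The isomonodromic derivative $q\partial_q$ becomes
$$\mathcal D=\lambda a\partial_a+(1-\lambda)b\partial_b.$$
There is $\mu\in\mathbb C$ such that $\mu\lambda$ and $\mu(1-\lambda)$ both have positive real part. Consequently every isomonodromic leaf tends to $a=b=0$ along $\log q=-\mu r$, $r\to+\infty$.

We extend $\mathcal G$ to the neck $\{xy=ab\}$ as the $\mathcal O$-module generated by six sections. We list them by their actions at $x=0$ and at $y=0$:
$$\begin{gathered}(L_0,-L_0),\qquad(W^0_0,W^0_0),\qquad(aW^+_{-\lambda},W^+_\lambda),\qquad(W^+_{1-\lambda},bW^+_{\lambda-1}),\\(W^-_\lambda,aW^-_{-\lambda}),\qquad(bW^-_{\lambda-1},W^-_{1-\lambda}).\end{gathered}\tag{4.2}$$
For example, the third pair expresses $ax^{-\lambda}W^+_{(x)}=y^\lambda W^+_{(y)}$. This sheaf is coherent. Where $x\ne0$ or $y\ne0$ it is free with the original frame, so it glues to the rest of the family.

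**Sewing tensor.** Let $p=(\lambda+j)/2\in\Pi_\lambda$. A homogeneous vector $m\in\mathbb F_{p+nk}$ has weight $\Delta(p)+n\lambda+N$, where $N\ge jn+kn^2$ is an integer. Attach to it the monomial $s^nq^{n\lambda+N}=a^{n+N}b^N$. Since $-k\le j\le k-1$, both exponents are nonnegative, and both vanish only for $|p\rangle$. Summing over dual bases gives
$$\Omega=\sum a^{n+N}b^N\,m\otimes m^\vee\in(\mathbb M_p\otimes\mathbb M_{-p})[[a,b]].$$
The adjoints of $L_n$ and $W_n$ are $L_{-n}$ and $-W_{-n}$. Hence the operators (4.2), and their multiples by powers of $x$ and $y$, kill $\Omega$.

We also allow *untwisted* nodes. For these $\lambda=0$, $a=1$ and $b=q$, both modules are $\mathcal W$, and $\Delta(p)$ is replaced by $0$.

**Proposition 4.4.** *Sew several pairs of punctures, indexed by $e$, and assume that $S$ meets every component before sewing. Let $\Psi$ be a block on the unsewn curve, possibly depending holomorphically on parameters. Then*
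$$\tilde\phi(\mathbf v)=\Psi\Big(\mathbf v\otimes\bigotimes\nolimits_e\Omega_e\Big)$$
*converges in a polydisc independent of $\mathbf v$, locally uniformly in the parameters, to a family of blocks. The family $\phi=\prod_eq_e^{\Delta(p_e)}\tilde\phi$ is flat along each $\mathcal D_e$.*

*Proof.* Expand a global section of $\mathcal G$ in powers of $(\mathbf a,\mathbf b)$. The coefficients are meromorphic sections on the unsewn curve. In their Ward identities the contributions of the nodes cancel, because (4.2) kills $\Omega$. So $\tilde\phi$ satisfies the Ward identities as a formal series.

Lift $\mathcal D_e$ locally by $x\partial_x+\mathcal D_e$ on the $e$-th neck, and trivially elsewhere. By the cohomology vanishing in Appendix A.2, relative vector fields with poles at $S$ correct these local lifts to a global one. The vertical part $\nu_e$ of the global lift is a section of $\mathcal G$, up to an extra term $x\partial_x$ on one branch of the $e$-th node. This term acts on $\Omega_e$ as $L_0\otimes1=\mathcal D_e+\Delta(p_e)$. The same cancellation gives
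$$(\mathcal D_e+\Delta(p_e))\,\tilde\phi(\mathbf v)=-\tilde\phi\big(T(\nu_e)\mathbf v\big),$$
which is (4.1) for $\phi$.

By Lemma 4.3, the formal vector $F=(\tilde\phi(\mathbf e_i))$ satisfies $\sum_e\mu_e\mathcal D_eF=\mathsf MF$ with a holomorphic matrix $\mathsf M$. On monomials of degree $n$ the operator on the left has eigenvalues of modulus at least $\delta n$, for some $\delta>0$.

Let $\|\cdot\|_n$ be the sum of the norms of the coefficients of degree $n$, each taken as a supremum over a compact set of parameters. Choose $c$ and $R$ with $\|\mathsf M\|_n\le cR^n$. Then
$$(\delta n-c)\,R^{-n}\|F\|_n\le c\sum_{i<n}R^{-i}\|F\|_i .$$
Thus $R^{-n}\|F\|_n$ grows at most polynomially, and $F$ converges. Lemma 4.3 gives convergence for every $\mathbf v$. ∎

## 5 Dimension of the space of conformal blocks

### 5.1 Three-punctured sphere

Place modules $\mathbb M_{p_i}$ with $2p_i\notin\mathbb Z$ at $0,1,\infty$, with coordinates $z,1-z,1/z$. Let $P$ be a flat $G$-bundle with trivializations of twists $2p_i$ at these points.

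Continue the trivializations to the upper half-plane, and let $\mathsf h_i$ be the image of $\mathsf h$ under the $i$-th one. The matrices $m_i=\exp(2\pi ip_i\mathsf h_i)$ lift the local monodromies to $\mathrm{SL}_2$. Their product, in the order given by the relation in the fundamental group, is a sign $\varepsilon$.

**Proposition 5.1.** *Assume that either (a) the $m_i$ generate an irreducible subgroup, or (b) $\mathsf h_1=\mathsf h_2=\mathsf h_3$. Then the space of blocks has dimension at most one, and it vanishes unless $\varepsilon=(-1)^{k-1}$. In case (a) with this sign, there is a block that is nonzero on $|p_1\rangle\otimes|p_2\rangle\otimes|p_3\rangle$.*

The proof compares an arbitrary block with a model one. Let $\Phi_{\mathbf p}$ be the unique Virasoro block on $\mathbb F_{p_1}\otimes\mathbb F_{p_2}\otimes\mathbb F_{p_3}$ equal to $1$ on the highest vectors.

As in [BGS26], let $G_k(x)$ be the product of the Barnes functions at $(x+j)/k$, $0\le j<k$, multiplied by the exponential of a quadratic polynomial so that $G_k(x+k)=\Gamma(x)G_k(x)$. It is entire and vanishes exactly on $\mathbb Z_{\le0}$. Put
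$$\mathsf N(\mathbf p)=\frac{\prod_{\epsilon_1\epsilon_2\epsilon_3=1}G_k\big(\frac{1+k}2+\epsilon_1p_1+\epsilon_2p_2+\epsilon_3p_3\big)}{\prod_iG_k(1+2p_i)},\qquad\epsilon_i=\pm1.$$

**Lemma 5.2.** *The functional $\phi^\circ=\sum_{\mathbf n\in\mathbb Z^3}\mathsf N(\mathbf p+k\mathbf n)\,\Phi_{\mathbf p+k\mathbf n}$ is a block for a flat $G$-bundle $P^\circ$ with trivializations at the punctures. These data depend continuously on $\mathbf p$.*

The proof is in Appendix A.3.

*Proof of Proposition 5.1.* Any block has the form $\phi=\sum c(\mathbf n)\Phi_{\mathbf p+k\mathbf n}$. Write $\langle\cdots\rangle_{\mathbf n}$ for its correlators with the vectors $|p_i+kn_i\rangle$ at the punctures, and let $e_i$ be the standard basis of $\mathbb Z^3$.

*Uniqueness in case (a).* The matrices $1,m_1,m_2,m_3$ span $\operatorname{Mat}_2$, so the $\mathsf h_i$ form a basis of $\mathfrak{sl}_2$. Suppose $c(\mathbf n)=0$. Since $W^0$ preserves Fock modules, the expansion of $\langle W^{\mathsf h_i}(z)\rangle_{\mathbf n}$ at the $i$-th puncture vanishes. Hence $\langle W^a(z)\rangle_{\mathbf n}=0$ for every $a$. By (3.4), all $c(\mathbf n\pm e_i)$ vanish, and by induction $\phi=0$. So a block is determined by any one of its coefficients.

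*The sign of the model.* The sign $\varepsilon^\circ$ of $P^\circ$ is constant by continuity. Take a generic point of the plane $\frac{1+k}2+p_1+p_2+p_3=0$. There $\mathsf N(\mathbf p)=0$ and $\mathsf N(\mathbf p+ke_1)\ne0$. By the previous step $P^\circ$ is reducible, so $\varepsilon^\circ=e^{2\pi i(\pm p_1\pm p_2\pm p_3)}$. Genericity forces the three signs to agree, and $\varepsilon^\circ=(-1)^{k-1}$.

*Existence in case (a).* An irreducible triple with given product is determined up to conjugation by its traces. So if $\varepsilon=\varepsilon^\circ$, then $P\cong P^\circ$, and the trivializations differ by torus elements, which act on the modules.

Any two arguments in the numerator of $\mathsf N$ add up to $1+k\pm2p_i$ for some $i$, so at most one of them is an integer. Therefore $\mathsf N(\mathbf p+k\mathbf n)\ne0$ for some $\mathbf n$. Thus $\phi^\circ\ne0$, and all its coefficients are nonzero by the first step.

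*Necessity of the sign in case (a).* Let $\phi\ne0$, choose $\mathbf n$ as just above, and normalize $c(\mathbf n)=\mathsf N(\mathbf p+k\mathbf n)$. Insert $W^{\mathsf h_i}$ near the $i$-th puncture. This shows that the functions $\langle W^{\mathsf h_i}\rangle_{\mathbf n}$ and $\langle W^{\mathsf h_i}W^{\mathsf h_j}\rangle_{\mathbf n}$ are the same for $\phi$ and $\phi^\circ$.

The three one-point functions are linearly independent, because $W^+,W^0,W^-$ give nonzero series with distinct leading exponents. By (3.1), the triples $(\mathsf h_i)$ and $(\mathsf h_i^\circ)$ are then bases of $\mathfrak{sl}_2$ with equal structure constants. They are conjugate, so $\varepsilon=\varepsilon^\circ$.

*Case (b).* Here each summand of $\phi$ is a block of $\mathcal W_0$. By (W3), $c(\mathbf n)\ne0$ requires $\sum_i(p_i+kn_i)=\frac{k-1}2-l$ with $0\le l<k$. This gives $\varepsilon=(-1)^{k-1}$ and fixes $n_1+n_2+n_3$. The function $\langle W^+(z)\rangle_{\mathbf n}$ shows that $c(\mathbf n+e_1)$, $c(\mathbf n+e_2)$ and $c(\mathbf n+e_3)$ vanish simultaneously. So one coefficient again determines the block. ∎

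### 5.2 Closed surface

Let $\rho$ and $(\gamma_e)$ be as in Proposition 2.1. Near each oriented $\gamma_e$ choose a trivialization with
$$\rho(\gamma_e)=\pm\exp(\pi i\lambda_e\mathsf h),\qquad 0\le\operatorname{Re}\lambda_e<1,\qquad\lambda_e\ne0.$$
For diagonal $\rho$ use the same $\mathsf h$ everywhere. Then $(\Sigma,\rho)$ is obtained by plumbing $2g-2$ spheres, with some parameters $s_e$. Put a vacuum point on each sphere.

Call $\mathbf p\in\prod_e\Pi_{\lambda_e}$ *admissible* if $\varepsilon=(-1)^{k-1}$ on every sphere, when $\mathbb M_{p_e}$ and $\mathbb M_{-p_e}$ are placed on the two branches of each node. Write
$$\exp(2\pi ip_e\mathsf h)=(-1)^{k-1}\delta_e\,\rho(\gamma_e).$$
Each value $\delta_e=\pm1$ occurs for $k$ choices of $p_e$. Admissibility says that the product of the $\delta_e$ at every vertex is $1$. In other words, $(\delta_e)$ is a $\mathbb Z_2$-cycle of the dual graph. There are $2^g$ such cycles, so there are exactly $D$ admissible labels.

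**Theorem 5.3.** *For every non-exceptional $\rho$ one has $\dim\mathcal B(C,\rho)=D$. For irreducible $\rho$, sewing the blocks of Proposition 5.1 gives a basis $(\phi_{\mathbf p})$ of flat sections near $\mathbf a=\mathbf b=0$, indexed by admissible labels.*

*Proof.* First let $\rho$ be irreducible or diagonal, and consider a block of the fiber at $\mathbf a=\mathbf b=0$. Apply Lemma 4.2, with $S'$ the set of branches of the nodes. The block comes from a unique system of correlators $\omega$ on the disjoint union of the spheres.

The complement of $S$ in this fiber is affine. So global sections of $\mathcal G$ approximate arbitrary local sections at the nodes to any order. By the residue theorem, $\omega$ is killed by the operators (4.2) at $a=b=0$ and by their multiples.

This means that $\omega$ is $\lambda_e$-highest on one branch of the $e$-th node and $(1-\lambda_e)$-highest on the other. Moreover, the two operators $L_0$ agree on $\omega$, and the two operators $W^0_0$ are opposite.

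By Proposition 3.1, $\omega=\sum\omega_{\mathbf p}$, where $\omega_{\mathbf p}$ has types $p_e,-p_e$ and defines a block with the modules $\mathbb M_{\pm p_e}$. By Proposition 5.1, $\omega_{\mathbf p}$ lies in a space of dimension at most one, and it vanishes unless $\mathbf p$ is admissible. So the central fiber has at most $D$ independent blocks.

By Lemma 4.3 the same bound holds near the origin. The isomonodromic leaf of $\rho$ enters this neighborhood, and the dimension does not depend on $C$. Hence $\dim\mathcal B(C,\rho)\le D$.

For irreducible $\rho$, Proposition 4.4 gives $D$ holomorphic families $\tilde\phi_{\mathbf p}$. At the origin they correspond to nonzero vectors of different types. They are therefore independent there and nearby, and they form a basis.

Irreducible representations are dense in $\mathcal R$, so semicontinuity gives $\dim\mathcal B(C,\rho)\ge D$ for every $\rho$. Finally, a reducible $\rho$ has conjugates converging to its semisimplification, so the upper bound extends to it. ∎

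A coherent sheaf of constant rank on a reduced space is locally free. Together with Section 4.2, this proves Theorem 1.1 i).

**Remark 5.4.** Grouping the terms of the sewing series by Fock modules gives
$$\phi_{\mathbf p}(\mathbf 1)=\sum_{\mathbf n\in\mathbb Z^{3g-3}}c_{\mathbf n}\,\mathbf s^{\mathbf n}\,\mathcal F(\mathbf p+k\mathbf n\,|\,\mathbf q),$$
where $\mathcal F$ is the genus $g$ Virasoro block and the $c_{\mathbf n}$ are nonzero constants. These are the higher genus analogues of the $k$-tau functions of [BGS26].

## 6 Conformal blocks as representations of the skein algebra

### 6.1 Loop operators

Let $\mathcal B_m$ be the space of blocks with $\mathbb X$ at $m$ points of $C$. By equivariance of $\mathbb X$, it does not depend on the trivializations of $P$ at these points. By Section 4.2 it is a local system on the space of $m$ unordered points with nonzero tangent vectors. A counterclockwise turn of one vector acts by $e^{2\pi ih}=-A^3$.

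Consider two nearby points $z,0$ of a chart, both with tangent vector $\partial_z$. Let $\sigma$ be the transport along their counterclockwise exchange. For $\phi\in\mathcal B_m$, insert the vacuum module at $0$ and define the *cup*
$$(\mathsf u\phi)(v_1\otimes v_2\otimes\mathbf v)=\phi\big(\mathcal E(v_1,z)v_2\otimes\mathbf v\big).$$

**Lemma 6.1.** *The cup $\mathsf u\colon\mathcal B_m\to\mathcal B_{m+2}$ is well defined, injective, holomorphic in parameters, and commutes with the connection in all directions. Cups at different points commute, and $\sigma\mathsf u=-A^{-3}\mathsf u$.*

*Proof.* After the two local coordinates are rescaled by $z$, the cup is the sewing of a sphere along an untwisted node. Proposition 4.4 gives convergence and holomorphic dependence. For two cups it gives convergence of the double series, hence commutativity. The coefficients of $\mathcal E$ span $\mathcal W$, which gives injectivity.

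In (4.1) choose a lift with poles only at an auxiliary point. Then $\nu$ is holomorphic in a disc containing $0$ and $z$. The Jacobi identity for $\mathcal E$ converts its action on $\mathbb X\otimes\mathbb X$ into its action on $\mathcal W$. Together with the $L_{-1}$-derivative property, this proves flatness. The last identity follows from (3.2). ∎

**Lemma 6.2.** *The image of $\sigma-A$ on $\mathcal B_{m+2}$ lies in the image of $\mathsf u$.*

The proof is in Appendix A.4.

We can now define the *cap* $\mathsf c\colon\mathcal B_{m+2}\to\mathcal B_m$ by
$$\sigma=A+A^{-1}\mathsf u\mathsf c.\tag{6.1}$$
Since $\mathsf u$ is injective, $\mathsf c$ is flat and commutes with cups and caps at other points. It is holomorphic in parameters, because the values of $\mathsf c\phi$ are Laurent coefficients in $z$ of values of $A(\sigma-A)\phi$. Lemma 6.1 gives
$$\mathsf c\mathsf u=-A^2-A^{-2},\qquad\sigma^{-1}=A^{-1}+A\,\mathsf u\mathsf c,\qquad\mathsf c\sigma=-A^{-3}\mathsf c.\tag{6.2}$$

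Take three nearby points on a line. A single point can pass a cup on either side, so $\sigma_{12}^{\pm1}\mathsf u_{23}=\sigma_{23}^{\mp1}\mathsf u_{12}$. By (6.1) and (6.2) this reads
$$A^{\pm1}\mathsf u_{23}(1-\mathsf c_{23}\mathsf u_{12})=A^{\mp1}\mathsf u_{12}(1-\mathsf c_{12}\mathsf u_{23}).$$
Since $A^4\ne1$, both sides vanish. Therefore
$$\mathsf c_{23}\mathsf u_{12}=\mathsf c_{12}\mathsf u_{23}=1.\tag{6.3}$$

**Proposition 6.3.** *Cups, caps and parallel transport define a representation $\mathsf L$ of $\mathrm{Sk}$ on $\mathcal B(C,\rho)$. It commutes with the connection and preserves holomorphic families of blocks.*

*Proof.* Put a framed link in Morse position with respect to the height, with horizontal framing. Read from the bottom, it is a path of configurations of points with tangent vectors, interrupted by births and deaths of pairs. We take the tangent vector of the chart to be the framing turned clockwise by a right angle. Assign parallel transport to the paths, $\mathsf u$ to the minima and $\mathsf c$ to the maxima.

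A generic isotopy consists of moves of four kinds, as in the presentation of framed tangles [Tur94, Ch. I]. Each preserves the resulting operator.

1. Isotopies through such positions preserve it by flatness.
2. Exchanging the heights of two critical points preserves it, because distant cups and caps commute.
3. Cancelling a maximum against a minimum preserves it by (6.3).
4. Turning the framing over at a critical point preserves it. Indeed, $\sigma\mathsf u=-A^{-3}\mathsf u$ and $\mathsf c\sigma=-A^{-3}\mathsf c$, while a full twist acts by $-A^3$.

The Kauffman relations are (6.1) and the first identity of (6.2). Stacking of links is composition of operators. Transport of marked points commutes with transport along Teichmüller space, because the mixed curvature vanishes. The remaining claims follow from the properties of $\mathsf u$ and $\mathsf c$. ∎

### 6.2 Spectrum of a loop operator

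**Proposition 6.4.** *In the setting of Section 5.2, assume that $\rho$ is irreducible on all pants and that no $\lambda_e$ is rational. Then*
$$\mathsf L_{\gamma_e}\phi_{\mathbf p}=2\cos(2\pi p_e/k)\,\phi_{\mathbf p}.$$

*Proof.* Represent $\gamma=\gamma_e$ by a fixed small circle around the branch that carries $\mathbb M_p$, where $p=p_e$.

*The operator is diagonal.* By Proposition 4.4 with one more node, $\mathsf u\tilde\phi_{\mathbf p}$ is holomorphic at $\mathbf a=\mathbf b=0$. Transport preserves this property: by Lemma 4.3 it solves a linear ODE whose coefficients are holomorphic in $(\mathbf a,\mathbf b)$. Caps preserve it too. Hence
$$\mathsf L_\gamma\tilde\phi_{\mathbf p}=\sum_{\mathbf p'}\ell_{\mathbf p'}\tilde\phi_{\mathbf p'}$$
with coefficients holomorphic at the origin.

Flatness gives $\mathcal D_f\ell_{\mathbf p'}=(\Delta(p'_f)-\Delta(p_f))\ell_{\mathbf p'}$ for every edge $f$. The eigenvalues of $\mathcal D_f$ on power series lie in $\mathbb Z\lambda_f+\mathbb Z$. On the other hand,
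$$\Delta(p_f')-\Delta(p_f)\in\frac{p'_f-p_f}k\,\lambda_f+\mathbb Q,\qquad p'_f-p_f\in\tfrac12\mathbb Z,\qquad|p'_f-p_f|<k.$$
So $\ell_{\mathbf p'}=0$ for $\mathbf p'\ne\mathbf p$, and $\ell=\ell_{\mathbf p}$ is constant.

*Reduction to a hypergeometric equation.* Place the two points of the cup on a ray from the puncture. Let $\mathsf Y$ carry the inner point once counterclockwise around the puncture, with its tangent vector turning with it.

The knot representing $\mathsf c\mathsf Y\mathsf u$ is $\gamma$ with one positive twist. To see the framing, fill in the puncture: $\mathsf Y$ then becomes a single twist. With $\mathsf e=A(\sigma-A)=\mathsf u\mathsf c$ we obtain
$$\mathsf e\,\mathsf Y\,\mathsf u\tilde\phi_{\mathbf p}=-A^3\ell\;\mathsf u\tilde\phi_{\mathbf p}.\tag{6.4}$$

Set $\mathbf a=\mathbf b=0$ and evaluate $\mathsf u\tilde\phi_{\mathbf p}$ on $\chi\otimes\chi$, placed at $x_1=\zeta x_2$ and $x_2$. Call the result $F$. In the expansion of $x_2^{2h}F$ at $\zeta=1$, every coefficient is holomorphic at $x_2=0$. By analytic continuation of the Laurent coefficients in $x_2$, the function itself is holomorphic at $x_2=0$ for all $\zeta\neq0,1$.

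So (6.4) also holds for the leading term of $F$, which is a nonzero multiple of
$$F_0=\langle p|Y\big(\mathcal E(\chi,x_1-x_2)\chi,x_2\big)|p\rangle.$$

*The eigenvalue.* The function $F_0$ is homogeneous of degree $-2h$ and solves the second order BPZ equation. The exponents of this equation are $-2h$ and $\frac1{2k}$ on the diagonal, and $\Delta(p\pm\frac12)-\Delta(p)-h$ when either point tends to $0$.

On the two-dimensional solution space, $\sigma$ therefore has eigenvalues $-A^{-3}$ and $A$, and the image of $\mathsf e$ lies in $\mathbb CF_0$. The operator $\mathsf Y$ has eigenvalues $Ae^{\pm2\pi ip/k}$.

The operator $(\sigma\mathsf Y)^2$ is the rigid rotation of the whole configuration, so it equals $1$. Also $\det(\sigma\mathsf Y)=-1$. Hence $\operatorname{tr}(\sigma\mathsf Y)=0$, and
$$-A^3\ell=\operatorname{tr}(\mathsf e\mathsf Y)=-A^2\operatorname{tr}\mathsf Y=-2A^3\cos(2\pi p/k).\qquad∎$$

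### 6.3 Central character, irreducibility and monodromy

We now prove parts ii)–iv) of Theorem 1.1.

**Single curves.** Include a non-contractible simple closed curve $\gamma$ in a pants decomposition. The representations satisfying the hypotheses of Proposition 6.4 are dense in $\mathcal R$. For them, $\mathsf T_k(\mathsf L_\gamma)$ acts on $\phi_{\mathbf p}$ by $2\cos2\pi p_e=\pm\operatorname{tr}\rho(\gamma)$. By flatness and continuity,
$$\mathsf T_k(\mathsf L_\gamma)^2=(\operatorname{tr}\rho(\gamma))^2\tag{6.5}$$
for all $C$ and all non-exceptional $\rho$.

**Generic irreducibility.** Choose a nonzero element $z_0=\sum c_\beta\beta^{(k)}$ of $Z$ that vanishes on the singular locus of $\operatorname{Spec}Z$. By Schur's lemma and (6.5), it acts on an irreducible subrepresentation of $\mathcal B(C,\rho)$ by $\sum\pm c_\beta\operatorname{tr}_\beta(\rho)$, for some choice of signs.

Each of these finitely many functions on $\mathcal R$ is nonzero, since the $\operatorname{tr}_\beta$ are linearly independent. Outside their zeros, Theorem 2.2 shows that the subrepresentation has dimension $D$. By Theorem 5.3 it is all of $\mathcal B(C,\rho)$.

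**Central character.** Thus $Z$ acts by scalars for generic $\rho$, and by continuity for all non-exceptional $\rho$. The scalar of $\beta^{(k)}$ is holomorphic in $\rho$, and its square is $\operatorname{tr}_\beta^2$. Since $\mathcal R$ is irreducible, it equals $\epsilon(\beta)\operatorname{tr}_\beta$ with a constant sign. This proves ii).

**Irreducibility.** By ii), the map $\beta^{(k)}\mapsto\epsilon(\beta)\operatorname{tr}_\beta$ is an algebra homomorphism $Z\to\mathbb C[\mathcal X^{\rm ev}]$. It takes a basis to a basis, so it is an isomorphism.

If $\rho$ is irreducible with trivial centralizer in $G$, its class is a smooth point of $\mathcal X$ with trivial stabilizer in $H^1(\Sigma,\mathbb Z_2)$. Such classes form a smooth dense open subset of $\mathcal X^{\rm ev}$. By Theorem 2.2, $\mathcal B(C,\rho)$ is then a $D$-dimensional module over $\operatorname{Mat}_D(\mathbb C)$. This proves iii).

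**Monodromy.** A mapping class $f$ identifies $\mathcal B(C,\rho)$ with $\mathcal B(f_*C,f_*\rho)$ and carries $\mathsf L_x$ to $\mathsf L_{f(x)}$. The operator $U_f$ is this identification followed by transport from $f_*C$ to $C$. Transport commutes with $\mathsf L$, so $U_f$ is an intertwiner. It is unique up to a scalar by iii) and Schur's lemma. This proves iv). ∎

## A Technical proofs

### A.1 Proof of Lemma 4.2

Let $J$ be one of the generators. By the strong residue theorem [FBZ04, §9.2], the series $\phi(J(z)\mathbf v)$ at the points of $S$ are expansions of one global section. Its poles at $S'$ are bounded independently of $\mathbf v$.

Let $f$ be a meromorphic function with poles only in $S$, nonconstant on every component. Place generators $J_1,\dots,J_r$ at arbitrary points of $S$, and consider
$$\prod_{i<j}\big(f(z_i)-f(z_j)\big)^{2d}\,\phi\big(J_1(z_1)\cdots J_r(z_r)\mathbf v\big).$$
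By locality this series does not depend on the order of the operators. Moving $J_i$ to the right bounds its pole in $z_i$. Moving it to the left shows that the series is a global section in $z_i$, coefficientwise in the other variables.

The series therefore lies in a tensor product of finite-dimensional spaces of global sections. Dividing by the prefactor gives a meromorphic correlator on $Y^r$. It is independent of $f$, and such functions separate points, so its poles lie on the diagonals.

Define the insertion of a word $J_{1(n_1)}\cdots J_{r(n_r)}\mathbf 1$ by iterated residues. We must check that it depends only on the corresponding vector of $\mathcal W$. At a given point this property does not depend on the chart, since changes of chart act compatibly on modes and on $\mathcal W$. Within a chart it is the vanishing of a family of holomorphic functions. It holds near $S$ by associativity in the modules, hence it holds everywhere.

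The resulting correlators have expansions $\phi(Y(v_1,z_1)\cdots Y(v_m,z_m)\mathbf v)$ at $S$. This gives symmetry, the OPE, the homomorphism property and uniqueness. The bounds at the punctures follow from those for the generators. ∎

### A.2 Proof of Lemma 4.3

Let $M$ be $\mathcal W$ or $\mathbb X$. For Li's filtration [Li05], $\operatorname{gr}\mathcal W$ is a commutative differential algebra generated by $T$, the $W^a$ and their derivatives. The generators $T,W^a$ are nilpotent by $C_2$-cofiniteness. So are their derivatives, since derivations preserve the nilradical.

The module $\operatorname{gr}M$ is finitely generated. Its quotient by all sufficiently high derivatives is thus finitely generated over a finite-dimensional algebra. The filtration is finite on each weight space. It follows that for every $N$, the vectors $J_{-n}v$, with $J$ a generator and $n\ge N$, span a subspace of finite codimension in $M$.

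The divisor $S$ is relatively ample. Hence $R^1\pi_*\mathcal G(N_0S)=0$ over a Stein neighborhood $U$, for some $N_0$. Every principal part at $S$ is then realized by a global section over $U$, modulo poles of order at most $N_0$.

For $n\ge N_0+d$ this gives a Ward relation expressing $J_{-n}\mathbf v$ through vectors of lower weight, with coefficients in $\mathcal O(U)$. Induction on the weight proves the first claim.

So $\mathcal H$ is a quotient of $\mathcal O^r$ by a subsheaf generated by global sections, and it is coherent. By Serre vanishing and Cartan's theorem B, sections on a fiber with poles at $S$ extend over $U$. This identifies the fibers of $\mathcal H$. ∎

### A.3 Proof of Lemma 5.2

**One degenerate field.** Let $\psi_+=e^{-\alpha/2}$ and $\psi_-=Q\psi_+$. These fields have null vectors at level 2, and
$$\psi_\varsigma(z)|p\rangle=z^{\varsigma p-\frac{k-1}2}\big(\nu_\varsigma(p)|p+\varsigma\tfrac k2\rangle+O(z)\big),\qquad\nu_+=1,\quad\nu_-=\binom{k-1-2p}{k-1}.$$
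Let $\hat\phi=\mathsf N\Phi$ on every triple of Fock modules, and put $v_i=|p_i\rangle$. The functions $\hat\phi(\psi_\varsigma(z)v_1,v_2,v_3)$ and $\hat\phi(v_1,\psi_{\varsigma'}(1-z)v_2,v_3)$ solve the same hypergeometric equation on $(0,1)$.

By Gauss' formula, the first pair is expressed through the second by the matrix
$$K_{\varsigma\varsigma'}(\mathbf p)=\frac{\nu_\varsigma(p_1)\,\mathsf N(\mathbf p+\varsigma\frac k2e_1)}{\nu_{\varsigma'}(p_2)\,\mathsf N(\mathbf p+\varsigma'\frac k2e_2)}\cdot\frac{\Gamma(1+2\varsigma p_1)\Gamma(-2\varsigma'p_2)}{\prod_\pm\Gamma(\frac12+\varsigma p_1-\varsigma'p_2\pm p_3)}.$$
The shift relation for $G_k$ and the reflection formula turn this into
$$K_{\varsigma\varsigma'}(\mathbf p)=-\frac{r_\varsigma(p_1)}{r_{\varsigma'}(p_2)}\,\frac{\cos\pi(\varsigma p_1-\varsigma'p_2+\varsigma\varsigma'p_3)}{\sin2\pi\varsigma'p_2},\qquad r_+=1,\quad r_-(p)=\frac{\pi}{(k-1)!\,\sin\pi(k-2p)}.$$
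Each shift $p_i\mapsto p_i+k$ multiplies $K$ by $(-1)^k$.

**Two degenerate fields.** For $0<w<z<1$, the functions with two insertions solve the regular singular BPZ system of rank 4. A solution with a given exponent at $w=0$, or at $z=1$, is determined by its leading coefficient there. We may therefore move the fields one at a time:
$$\hat\phi\big(\psi_\varsigma(z)\psi_\tau(w)v_1,v_2,v_3\big)=\sum_{\varsigma',\tau'}K_{\varsigma\varsigma'}(\mathbf p+\tau\tfrac k2e_1)\,K_{\tau\tau'}(\mathbf p+\varsigma'\tfrac k2e_2)\,\hat\phi\big(v_1,\psi_{\tau'}(1-w)\psi_{\varsigma'}(1-z)v_2,v_3\big).$$
The coefficients are quadratic in $K$, so they are periodic under $k\mathbb Z^3$.

We have $\psi_+(z)\psi_+(w)=(z-w)^{k/2}(W^+(w)+\cdots)$. Applying $Q$ shows that $\psi_-\psi_++(-1)^k\psi_+\psi_-$ and $2(-1)^k\psi_-\psi_-$ give $W^0$ and $W^-$ in the same way. The product $\psi_-\psi_+$ begins with a nonzero multiple of $(z-w)^{1-3k/2}\mathbf 1$.

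Take one of the three regular combinations on the left. For generic $\mathbf p$, the singular product cannot then occur on the right. Letting $z\to w$, we find that the differential $\langle W^a\rangle$ defined at $0$ continues to the differential $\langle W^{\varkappa a}\rangle$ defined at $1$. The linear map $\varkappa$ is holomorphic in $\mathbf p$ and periodic under $k\mathbb Z^3$.

By periodicity, the same $\varkappa$ serves all summands of $\phi^\circ$. The Virasoro Ward identities extend the statement to descendants.

Since $\mathsf N$ is symmetric, the argument also applies to the pair $0,\infty$, after the change $z\mapsto z/(z-1)$. This change multiplies the summands by factors $e^{\pm\pi i\Delta(p_i+kn_i)}$. Each is a constant times a character of $n_i$, and is absorbed by a torus element.

**The bundle.** For generic $\mathbf p$, the differentials $\mathbf v\mapsto\phi^\circ(W^a(z)\mathbf v)$ thus form a local system of rank 3, identified with $\mathfrak{sl}_2$ at each puncture. The construction of the correlators of generators in Appendix A.1 uses only this linear structure. So the two-point functions exist globally.

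By (3.1), the leading singularity of their antisymmetric part computes the Lie bracket in each of the three identifications. Hence the transition maps lie in $\operatorname{Aut}(\mathfrak{sl}_2)=G$.

By continuity, this property and the relation among the three monodromies hold whenever all $2p_i\notin\mathbb Z$. This defines $P^\circ$. The residue theorem gives the Ward identities for $\phi^\circ$. ∎

## A Technical proofs (continued)

### A.4 Proof of Lemma 6.2

Extend a block in $\mathcal B_{m+2}$ to a flat family $\phi_z$, with the two points at $z$ and $0$. Add an auxiliary vacuum point, and let $\mathbf M'$ be the product of the modules at all the other points.

**Expansion at $z=0$.** After the two coordinates are rescaled by $z$, this is the plumbing family of an untwisted node with $q=z$. Use Lemma 4.3 and the lift of $q\partial_q$ from the proof of Proposition 4.4. They show that the functions
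$$z^{\operatorname{wt}v_1+\operatorname{wt}v_2}\,\phi_z(v_1\otimes v_2\otimes\mathbf v)$$
are combinations, with holomorphic coefficients, of the components of one solution of a linear system with a simple pole. So they have convergent expansions in $z^{\mu+n}\log^jz$, with $n\ge0$ and $(\mu,j)$ in a fixed finite set.

All correlators of $\phi_z$ have such expansions, locally uniformly in the insertion points. Indeed, decomposing $\phi_z$ under the monodromy in $z$ gives Laurent expansions. The vanishing of their low coefficients can be tested at the auxiliary point.

**The intertwining operator.** For $v\in\mathcal W$ and large $N$, the function $w^N(w-z)^N\langle v(w)\cdots\rangle$ is holomorphic in $w$ in a fixed disc. Hence the coefficients of the expansion in $z$ have poles of bounded order at $w=0$. They are systems of correlators on the curve $Y'$ obtained by merging the two punctures.

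The residue theorem for $w^i(w-z)^j\langle v(w)\cdots\rangle$ in the disc is the Jacobi identity. Flatness is the $L_{-1}$-derivative property. So the expansion is a logarithmic intertwining operator $\mathcal I$ from $\mathbb X\times\mathbb X$ to the module $\operatorname{Hom}(\mathbf M',\operatorname{Cor}(Y'))$.

Its image is graded by the generalized weights $\mu+n$. The $\mathbb N$-gradable image of an intertwining operator from two $C_1$-cofinite modules is $C_1$-cofinite [Miy13]. The universal property of the fusion product therefore gives $\mathcal I=\psi\circ\mathcal Y$. Here $\mathcal Y$ is the universal intertwining operator, and $\psi$ is a block with $\mathbb X\boxtimes\mathbb X$ at $0$.

**The exchange.** The exchange of the two points is a half-turn of one around the other, followed by a translation of both. By Taylor's formula it replaces $\mathcal I(v_1,z)v_2$ by
$$e^{zL_{-1}}\mathcal I(v_2,e^{\pi i}z)v_1=\psi\,\mathsf R\,\mathcal Y(v_1,z)v_2 .$$
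By (3.2), $(\sigma-A)\phi=\mathsf u(\psi\circ\iota)$. ∎
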